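\documentclass[12pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\def\P{\mathbb P}
\def\O{{\mathcal O}}
\def\K{{\mathcal K}}
\def\fa{{\mathfrak a}}
\def\eps{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Intersections of many quadrics and the geometric conjecture of
Eisenbud, Green and Harris}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that $n+e$ independent quadrics of $\P^n$ with finite
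intersection have in common at most
$2^{\,n-\sqrt{2e}+O(e^{1/4}\log(e+1))}$ points in linearly general
position, uniformly in $n$. The exponent is sharp up to the error
term. This is the asymptotic form of the geometric conjecture of
Eisenbud, Green and Harris in higher Castelnuovo theory. We deduce it
from a structure theorem for arbitrary finite intersections of
quadrics. As applications, we bound the degree of any variety cut out
by many quadrics, and the rank of a symmetric Schwarzenberger bundle
whose jumping hyperplanes recover its variety.
\end{abstract}

\leftline{2020 Mathematics subject classification: 14N05, 14J60, 13D40, 15A66}

\section*{Introduction}

A Steiner bundle on a projective space is another way of writing a
multiplication map, and the geometry behind the map can often be read
from the jumping hyperplanes of the bundle. This is how Vall\`es
\cite{Va} and Ancona and Ottaviani \cite{AO} completed the Torelli
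theorem of Dolgachev and Kapranov \cite{DK}. In minimal rank, too many
jumping hyperplanes force a whole rational normal curve of them.
Arrondo \cite{Ar} attached a Schwarzenberger bundle of higher rank to
any variety $X$ with two globally generated bundles $L,M$. He asked
when all its jumping hyperplanes come from points of $X$, and he bounded
$h^0(L\otimes M)$ from below in terms of $\dim X$. Lazarsfeld and
Sheridan \cite{LS} answered his question when one of the two bundles is
sufficiently positive with respect to the other.

In the symmetric case, where $L=M$ is a very ample line bundle, the set
of jumping hyperplanes is the intersection of the quadrics containing
$X$. The rank of the bundle is small exactly when there are many such
quadrics. One then expects that a variety of large degree cannot be
recovered from the bundle. After passing to a linear section, this
becomes the basic problem of higher Castelnuovo theory:

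\begin{question}\label{q1}
What is the largest number $\delta(n,e)$ of points in linearly general
position in $\P^n$ that lie on $n+e$ independent quadrics with finite
intersection?
\end{question}

B\'ezout's theorem gives $\delta(n,0)=2^n$. For $1\le e\le\binom n2$, let
$b$ be the integer with $\binom{b-1}2<e\le\binom b2$. Eisenbud, Green and
Harris (\cite{EGH}, Conjecture $\mathrm{II}_{m,r}$) conjectured that, for
points in uniform position, the answer is
\begin{equation}\label{conj}
\Big(b+1+\binom b2-e\Big)\,2^{\,n-b},
\end{equation}
a number between $(b+1)2^{n-b}$ and $(2b-1)2^{n-b}$. The case
$e=\binom{n-1}2-1$ is Castelnuovo's lemma. The next case is due to Fano
and to Eisenbud and Harris \cite{EH}, and Petrakiev \cite{Pe} proved
the two following ones for points in symmetric position. Alzati and
Sierra \cite{AS} improved the bound $2^n$ under a hypothesis on the
map defined by the quadrics, and asked for a bound that takes their
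number into account.

The same paper \cite{EGH} contains an algebraic conjecture, on Hilbert
functions of ideals containing a regular sequence, which has recently
been proved in characteristic zero \cite{OA}. That statement makes no
hypothesis on the position of the points, and for this reason it gives
no bound below $2^{n-1}$ as long as $e<n$. To go further one has to
understand the sets that exceed \eqref{conj}:

\begin{question}\label{q2}
What does a finite intersection of $n+e$ quadrics look like when it has
many more than $2^{n-b}$ points?
\end{question}

We answer Question \ref{q2} by showing that the surplus lies on a few
hyperplanes. Precisely, with $r=\lceil\sqrt b\,\rceil$, all but at most
$(b+1)^{8r}2^{n-b}$ of the points lie on a union of at most $b^r$
hyperplanes (Theorem \ref{main}). For Question \ref{q1} this gives, for
all $n$ and $e$,
$$(b+1)\,2^{n-b}\ \le\ \delta(n,e)\ \le\ (b+1)^{9r}\,2^{n-b}$$
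(Corollary \ref{lgp}). Hence
$$\log_2\frac{2^n}{\delta(n,e)}=\sqrt{2e}+O\big(e^{1/4}\log(e+1)\big),$$
with an absolute constant. So the conjecture holds asymptotically, with
an error that does not depend on the dimension. We do not prove the
exact formula \eqref{conj}.

The proof cuts the coordinate ring with generic hyperplanes and with
square roots of generic quadrics of the system. These square roots are
linear forms with coefficients in Clifford algebras, as in \cite{BEH},
and each of them divides the degree by at most two. The idea of studying
a regular sequence through linear forms with coefficients in a division
algebra comes from \cite{OA}, although we use no result of that paper.
Our division algebras are provided by a theorem of Aubry and Lemaire
\cite{AL} and Le Bruyn \cite{LB}. We also differentiate relations among
generic forms, as in Terracini's lemma, and look for a stationary value
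of a monotone sequence, as \AA dlandsvik \cite{Ad} and Blomenhofer and
Casarotti \cite{BC} do for secant varieties. Here stationarity produces
a small matrix of ordinary linear forms, and the hyperplanes are found in
its degeneracy locus.

Section 1 relates Steiner bundles to quadrics, gives the examples showing
that our results are sharp, and constructs the generic forms. Section 2
studies the multipliers of the resulting section and extracts the matrix
(Proposition \ref{matrix}). Section 3 counts the points on and off its
degeneracy locus. It ends with the applications to varieties of any
dimension (Corollary \ref{varieties}) and to Arrondo's question
(Corollary \ref{torelli}), and with some comments on what remains open.

\section{Symmetric Steiner bundles and generic linear forms}

\noindent{\bf General notation.} The ground field $k$ is algebraically
closed of characteristic zero, and tensor products without a subscript
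are over $k$. We write $V$ for the space of linear forms on $\P^n$, with
basis $x_0,\dots,x_n$, and $Z(I)$ for the set of zeros of a subspace
$I\subset S^2V$. A finite set is in {\it linearly general position} if it
spans $\P^n$ and no hyperplane contains more than $n$ of its points. Given
$e\ge1$, the integers $b,r\ge2$ are always defined by
$$\binom{b-1}2<e\le\binom b2,\qquad r=\lceil\sqrt b\,\rceil .$$

\begin{definition}
Suppose that $I\subset S^2V$ contains no product of two nonzero linear
forms. The {\it symmetric Steiner bundle} $F_I$ on the dual space
${\P^n}^*$ is the cokernel of the multiplication map
$V\otimes\O(-1)\to(S^2V/I)\otimes\O$.
\end{definition}

If an irreducible variety $X$ is embedded by the complete linear system
of $L$ and $I$ is the space of quadrics containing it, then $F_I$ is the
Schwarzenberger bundle of $(X,L,L)$ with its trivial summands removed.
Both bundles have the same jumping hyperplanes, and we regard these as
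points of $\P^n$.

\begin{lemma}\label{jumping}
The set of jumping hyperplanes of $F_I$ is $Z(I)$.
\end{lemma}

\begin{proof}
By \cite{Ar}, Lemma 2.2(ii), the jumping pairs are the tensors of rank one
in $(S^2V/I)^*\subset V^*\otimes V^*$. These tensors are symmetric, so they
have the form $p\otimes p$ with $p$ a zero of $I$.
\end{proof}

\begin{example}\label{sharp}
Let $1\le e\le\binom n2$. Take in $\P^{n+1}$ a cone of codimension $b$ over
a rational normal curve of degree $b+1$, and cut it with $n-b$ general
quadrics. This gives an irreducible nondegenerate curve of degree
$(b+1)2^{n-b}$. Its general hyperplane section is in linearly general
position and is cut out by $\binom{b+1}2+n-b=n+\binom b2$ independent
quadrics. Any $n+e$ general ones among them have finite intersection.
Hence $\delta(n,e)\ge(b+1)2^{n-b}$.
\end{example}

\begin{example}\label{special}
Without a hypothesis of position there can be far more points. For
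$e<n$, the quadrics $x_i^2-x_0x_i$ $(1\le i\le n)$ and $x_1x_i$
$(2\le i\le e+1)$ have more than $2^{n-1}$ common zeros, most of them on
the hyperplane $x_1=0$.

One hyperplane is not always enough. In $\P^{2a}$ take two subspaces of
dimension $a$ meeting at a point, and in each of them a general complete
intersection of $a$ quadrics through that point. The union has
$2^{a+1}-1$ points and is cut out by $2a+a^2$ quadrics, whereas $n-b$ is
about $(2-\sqrt2)a$.
\end{example}

{\it From here to Lemma \ref{on}, we fix a subspace $I\subset S^2V$ of
dimension $n+e$, with $e\ge1$, such that $Z=Z(I)$ is finite and spans
$\P^n$.} Reducible quadrics are now allowed in $I$. We put
$R=\Sym V/(I)$. No nonzero element of $I$ is divisible by a linear form
that vanishes nowhere on $Z$. Hence $n+e\le\binom{n+1}2$, and $b\le n$.

Choose $q_1,\dots,q_n\in I$ with finitely many common zeros. Their general
linear combination is nondegenerate. Otherwise, by Bertini's theorem,
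all of them would be singular at one point, and their set of zeros would
be a cone with more than one point.

We set $j=n-b+1$ and fix a set of indices
$$\Omega=H\sqcup Q,\qquad |H|=5r+1,\qquad |Q|=j+2r .$$
The indices in $H$ will stand for hyperplanes and those in $Q$ for
quadrics. Let $K=k(t_{\alpha i}:\alpha\in Q,\ 1\le i\le n)$ be a field of
rational functions. For each $\alpha\in\Omega$ we introduce elements
$c_{\alpha0},\dots,c_{\alpha n}$ as follows.
\begin{itemize}
\item If $\alpha\in H$, they are new commuting indeterminates.
\item If $\alpha\in Q$, they are the generators of the Clifford algebra
$C_\alpha$ over $K$ of the form $q_\alpha=\sum_it_{\alpha i}q_i$, so that
$(\sum_ip_ic_{\alpha i})^2=q_\alpha(p)$ for all $p$.
\end{itemize}
For $\Sigma\subset\Omega$ we put
$$K_\Sigma=K(c_{\alpha i}:\alpha\in\Sigma\cap H),\qquad
A_\Sigma=K_\Sigma\otimes_K\bigotimes_{\alpha\in\Sigma\cap Q}C_\alpha .$$
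The last product is the ordinary tensor product over $K$, so elements
with different indices commute. The {\it generic forms} are
$$\ell_\alpha=\sum_ix_ic_{\alpha i}\in R_1\otimes A_\Omega .$$
They commute with each other, and $\ell_\alpha^2=q_\alpha=0$ in
$R\otimes A_\Omega$ for $\alpha\in Q$. They generate the right ideal
$$\fa=\sum_{\alpha\in\Omega}\ell_\alpha(R\otimes A_\Omega),$$
and the sign $\equiv$ will mean congruence modulo $\fa$.

Both kinds of forms can be differentiated. For $v=\sum v_ix_i\in V$ we
define an operator $\partial_\alpha^v$ on $A_\Omega$, and hence on
$R\otimes A_\Omega$. If $\alpha\in H$, it is the derivation
$\sum_iv_i\,\partial/\partial c_{\alpha i}$. If $\alpha\in Q$, it is left
multiplication by the $K$-linear combination $c_\alpha^v$ of the
$c_{\alpha i}$ such that $c_\alpha^vc_{\alpha i}+c_{\alpha i}c_\alpha^v=v_i$
for all $i$; this exists and is unique because $q_\alpha$ is
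nondegenerate. Put $\eps_{\alpha\beta}=-1$ if $\alpha=\beta\in Q$, and
$\eps_{\alpha\beta}=1$ otherwise. Letting $\ell_\beta$ and $v$ act by left
multiplication, we have
\begin{equation}\label{rules}
\partial_\alpha^v\ell_\beta=\eps_{\alpha\beta}\,\ell_\beta\partial_\alpha^v+\delta_{\alpha\beta}\,v,
\qquad
\partial_\alpha^v\partial_\beta^w-\eps_{\alpha\beta}\,\partial_\beta^w\partial_\alpha^v\in K .
\end{equation}
For $\alpha\in Q$ we also use the automorphism $\sigma_\alpha$ of
$A_\Omega$ that changes the sign of the $c_{\alpha i}$. It preserves
$\fa$.

\begin{lemma}\label{descent}
\begin{enumerate}
\item[(i)] For $\alpha\in Q$, the $\partial_\alpha^v$, the automorphism
$\sigma_\alpha$ and the right multiplications generate
$\End_K(C_\alpha)$. So, for any $K$-vector space $E$, a subspace of
$E\otimes_KC_\alpha$ stable under them has the form
$E'\otimes_KC_\alpha$.
\item[(ii)] Let $\Sigma'\subset\Sigma$, and let $E$ be a
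finite-dimensional vector space over $K_{\Sigma'}$. A $K_\Sigma$-subspace
of $E\otimes_{K_{\Sigma'}}K_\Sigma$ stable under the $\partial_\alpha^v$
with $\alpha\in(\Sigma\setminus\Sigma')\cap H$ is spanned by elements of
$E$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For $c,c'$ in the span of the $c_{\alpha i}$, the operators
$a\mapsto ca$ and $a\mapsto\sigma_\alpha(a)c'$ anticommute. They give a
homomorphism to $\End_K(C_\alpha)$ from the Clifford algebra of
$q_\alpha\perp-q_\alpha$, which is simple and has the same dimension.

(ii) Take a basis of the subspace in reduced echelon form. The
derivatives of its vectors lie in the subspace and have zero pivot
coordinates, so they vanish.
\end{proof}

The next lemma is the main place where the finiteness of $Z$ matters. It
rests on the following theorem (\cite{AL}, \cite{LB}; see also
\cite{Vc}, Theorem 2.3): {\it if $Q_1,\dots,Q_N$ are quadratic forms in
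$N$ variables over an algebraically closed field $k'$ of characteristic
zero, with no common zero in $\P^{N-1}$, then the Clifford algebra of
$\sum t_iQ_i$ over $k'[t_1,\dots,t_N]$ has no zero divisors.}

Fix an index $o\in H$. For $\alpha\in Q$ and $1\le i\le n$, put
$$c'_{\alpha i}=c_{\alpha i}-\frac{c_{oi}}{c_{o0}}\,c_{\alpha0},\qquad
\ell'_\alpha=\sum_{i=1}^nx_ic'_{\alpha i}
=\ell_\alpha-\ell_o\,\frac{c_{\alpha0}}{c_{o0}} .$$
For $\Sigma\ni o$, let $D_\Sigma\subset A_\Sigma$ be the
$K_\Sigma$-subalgebra generated by the $c'_{\alpha i}$ with
$\alpha\in\Sigma\cap Q$.

\begin{lemma}\label{division}
\begin{enumerate}
\item[(i)] $D_\Sigma$ is a division algebra. The products of distinct
elements $c_{\alpha0}$, $\alpha\in\Sigma\cap Q$, form a basis of
$A_\Sigma$ as a left $D_\Sigma$-space.
\item[(ii)] If $|\Sigma\cap Q|\le n$, the forms $\ell'_\alpha$ with
$\alpha\in\Sigma\cap Q$ are linearly independent in the right
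$D_\Sigma$-space $\bigoplus_{i\ge1}x_iD_\Sigma$.
\end{enumerate}
Neither statement depends on the size of $H$ or $Q$.
\end{lemma}

\begin{proof}
(i) The $c'_{\alpha i}$ generate the Clifford algebra of the restriction
of $q_\alpha$ to the hyperplane $\ell_o=0$, which gives the basis. On
this hyperplane $q_1,\dots,q_n$ have no common zero. Write one copy of
their restrictions, in separate variables, for each $\alpha\in Q$, and
apply the quoted theorem with $N=n|Q|$. It says that the graded tensor
product of the corresponding Clifford algebras, taken with polynomial
coefficients in the $t_{\alpha i}$, has no zero divisors.

This algebra is graded by $\mathbb Z^Q$, and in the ordinary tensor
product the products of homogeneous elements only change by signs.
Looking at leading terms, we see that the ordinary tensor product has no
zero divisors either. After inverting the nonzero polynomials in the
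$t_{\alpha i}$, the same holds for $D_\Sigma$. Since $D_\Sigma$ has finite
dimension over $K_\Sigma$, it is a division algebra.

(ii) We add one index $\alpha\in Q$ at a time. Let
$\Sigma'=\Sigma\setminus\{\alpha\}$, and let $U$ be the quotient of
$\bigoplus_{i\ge1}x_iD_{\Sigma'}$ by the previous forms. Then $U\ne0$, and
$c'_{\alpha1},\dots,c'_{\alpha n}$ are part of a left basis of $D_\Sigma$
over $D_{\Sigma'}$. So $\ell'_\alpha$ is not zero in
$U\otimes_{D_{\Sigma'}}D_\Sigma$.
\end{proof}

We will count points by means of the graded $R\otimes K$-module
$$M=(R\otimes A_Q)\Big/\sum_{\alpha\in Q}\ell_\alpha(R\otimes A_Q).$$
Its size, relative to that of $M_0=A_Q$, depends on $b$ and not on $n$:

\begin{lemma}\label{size}
We have $\dim_KM_m\le b^m\dim_KA_Q$ for all $m$. For $m\ge b$, we have
$M_m\otimes_KK_{\{o\}}=\ell_o(M_{m-1}\otimes_KK_{\{o\}})$.
\end{lemma}

\begin{proof}
Let $\bar R=(R\otimes K_{\{o\}})/(\ell_o)$. Both claims follow if the
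quotient of $\bar R_m\otimes_KA_Q$ by the multiples of $j$ of the forms
$\ell_\alpha$, $\alpha\in Q$, has dimension at most
$\binom{b-1}m\dim_KA_Q$. The ratio of this dimension to $\dim_KA_Q$ does
not change when we add or remove indices other than the $j$ chosen ones.
So we may compute it with $|Q|=n$.

Let $D=D_{Q\cup\{o\}}$. By Lemma \ref{division}(ii), the $n$ forms
$\ell'_\alpha$ span the linear forms of $\bar R$ with coefficients in $D$.
They commute and have square zero, so the forms of degree $m$ are
spanned over $D$ by products of $m$ distinct $\ell'_\alpha$. Only
$\binom{n-j}m=\binom{b-1}m$ of these products avoid the chosen indices.
\end{proof}

\section{Multipliers of a generic section}

{\it In this section we assume that $R_2\not\subset\fa$.} We regard
$(R\otimes A_\Omega)/\fa$ as the coordinate ring of a generic section. We
will see that the $e$ extra quadrics make this section degenerate. A
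linear section of a variety can be degenerate because it carries
nonconstant functions, and the following definition gives a substitute
for those functions.

\begin{definition}
For $\Sigma\subset\Omega$, put
$$N_\Sigma=\{u\in V\otimes A_\Sigma\ |\ Vu\subset\fa\},\qquad
V_\Sigma=(V\otimes A_\Sigma)/N_\Sigma .$$
Thus $V_\Sigma\subset V_\Omega$, and the product of an element of
$V_\Omega$ by a linear form is well defined modulo $\fa$. A {\it
multiplier over $\Sigma$} is a $k$-linear map $\theta:V\to V_\Sigma$ such
that for each $g\in V$ there is $h\in V\otimes A_\Omega$ with
$$g\,\theta(v)\equiv v\,h\quad\text{for all }v\in V .$$
The multipliers over $\Sigma$ form a right $A_\Sigma$-module $G_\Sigma$.
It contains the natural map $\iota:V\to V_\Sigma$, which is not zero by
our assumption.
\end{definition}

\begin{lemma}\label{basic}
\begin{enumerate}
\item[(i)] If $u\in N_\Sigma$ and $\alpha\in\Sigma$, the map sending $v$
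to the class of $\partial_\alpha^vu$ is in $G_\Sigma$.
\item[(ii)] If $\theta\in G_\Sigma$ and $f,g,w\in V$, then
$fg\,\theta(w)\equiv wg\,\theta(f)$.
\item[(iii)] If $\theta\in G_\Sigma$ and $\alpha\in H$, then
$\theta(\ell_\alpha):=\sum_i\theta(x_i)c_{\alpha i}$ is zero in
$V_\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $gu=\sum_\beta\ell_\beta h_\beta$, then \eqref{rules} gives
$g\,\partial_\alpha^vu\equiv vh_\alpha$, which is (i). With $h$ as in the
definition, both sides of (ii) are congruent to $fwh$, and
$g\,\theta(\ell_\alpha)\equiv\ell_\alpha h\equiv0$.
\end{proof}

\begin{remark}\label{ranks}
Define the {\it rank} of a right $A_\Sigma$-module to be its dimension
over $K_\Sigma$ divided by that of $A_\Sigma$. A permutation of $\Omega$
preserving $H$ and $Q$ induces an automorphism of $R\otimes A_\Omega$
preserving $\fa$. Hence the ranks of $V_\Sigma$ and $G_\Sigma$ depend only
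on the {\it type} $(|\Sigma\cap H|,|\Sigma\cap Q|)$ of $\Sigma$.

If $\Sigma$ contains an index $o\in H$, these ranks are integers. Indeed,
$\fa$ is generated by the $\ell_\alpha$ with $\alpha\in H$ and the
$\ell'_\alpha$ with $\alpha\in Q$, all of which have coefficients in
$D_\Omega$. So the conditions defining $N_\Sigma$ and $G_\Sigma$ can be
checked on each component with respect to the basis of Lemma
\ref{division}(i). It follows that $N_\Sigma,V_\Sigma,G_\Sigma$ are
obtained by applying $\otimes_{D_\Sigma}A_\Sigma$ to the right
$D_\Sigma$-spaces $N^D_\Sigma,V^D_\Sigma,G^D_\Sigma$ defined in the same
way with $D$ in place of $A$.
\end{remark}

We call $\Sigma$ {\it admissible} if $1\le|\Sigma\cap H|\le3r+1$ and
$|\Sigma\cap Q|\ge j$. The expected rank of $V_\Sigma$ is $n+1-|\Sigma|$.
The number of quadrics forces it to be smaller:

\begin{lemma}\label{defect}
If $\Sigma$ is admissible, then $1\le\rk V_\Sigma\le n-|\Sigma|\le b-2$.
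\end{lemma}

\begin{proof}
The first inequality holds because $\iota\ne0$, and the last because
$|\Sigma|\ge j+1$. If $\Sigma'=\Sigma\cup\{\alpha\}$ with
$\alpha\notin\Sigma$, the surjection
$V_\Sigma\otimes_{A_\Sigma}A_{\Sigma'}\to V_{\Sigma'}$ kills
$\ell_\alpha$. This element is not zero in the source, since the
$c_{\alpha i}$ are part of a basis of $A_{\Sigma'}$ over $A_\Sigma$. Thus
each new index lowers the rank by at least one, and it is enough to treat
$\Sigma=\{o\}\cup Q_0$ with $o\in H$, $Q_0\subset Q$ and $|Q_0|=j$.

Put $D=D_\Sigma$ and $S=(R\otimes D)/(\ell_o)$. As right $D$-spaces, $S_1$
has dimension $n$ and $S_2$ has dimension
$\binom{n+1}2-n-e=\binom n2-e$. Suppose that $\rk V_\Sigma\ge n-j$. The
image $\bar N$ of $N_\Sigma^D$ in $S_1$ then has dimension at most $j$, so
by Lemma \ref{division}(ii) the forms $\ell'_\alpha$, $\alpha\in Q_0$, are
a basis of it. Consider
$$\psi:S_1^{\oplus j}\to S_2,\qquad
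(f_\alpha)\mapsto\sum_{\alpha\in Q_0}\ell'_\alpha f_\alpha .$$
An element of the kernel lifts to a relation
$\sum\ell_\alpha f_\alpha\in\ell_o(V\otimes A_\Sigma)$, and applying
$\partial_\alpha^v$ gives $vf_\alpha\equiv0$. Hence
$\ker\psi\subset\bar N^{\oplus j}$.

On the other hand, the products $\ell'_\alpha\ell'_\beta$ with
$\alpha<\beta$ are independent in $S_2$. For if we apply
$\partial_\alpha^v\partial_\beta^w$ to a relation with coefficients
$\lambda_{\alpha\beta}\in D$, we get $vw\lambda_{\alpha\beta}\equiv0$ for
all $v,w$, and $\lambda_{\alpha\beta}\ne0$ would give $R_2\subset\fa$.
These products lie in $\psi(\bar N^{\oplus j})$. Therefore
$$\binom n2-e\ \ge\ \rk\psi\ \ge\ jn-j^2+\binom j2
\ =\ \binom n2-\binom{b-1}2,$$
which contradicts the definition of $b$.
\end{proof}

The following vanishing will replace all second order computations.

\begin{lemma}\label{bilinear}
Let $\Sigma$ be admissible, and let $B:V\times V\to V_\Sigma$ be a
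$k$-bilinear map such that $B(v,\cdot)$ and $B(\cdot,v)$ are in
$G_\Sigma$ for all $v\in V$. Then $B=0$.
\end{lemma}

\begin{proof}
Taking components as in Remark \ref{ranks}, we may assume that $B$ has
values in $V_\Sigma^D$. There are at least $2r$ indices in
$H\setminus\Sigma$. For $\alpha<\beta$ among them, consider the elements
$$B(\ell_\alpha,\ell_\beta)=\sum_{i,l}B(x_i,x_l)\otimes c_{\alpha i}c_{\beta l}
\ \in\ V_\Sigma^D\otimes_{K_\Sigma}K_\Omega .$$
This is a space of dimension at most $b-2<\binom{2r}2$ over the division
algebra $D_{\Sigma\cup H}$. So there is a relation
$\sum B(\ell_\alpha,\ell_\beta)\lambda_{\alpha\beta}=0$ with some
$\lambda_{\alpha\beta}\ne0$. For that pair, apply
$\partial_\alpha^v\partial_\beta^w$ and map the result to $V_\Omega$. Every
term in which $B$ still has a generic form as an argument vanishes, by
Lemma \ref{basic}(iii). What remains is
$B(v,w)\lambda_{\alpha\beta}=0$. Hence $B(v,w)=0$.
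\end{proof}

\begin{lemma}\label{monotone}
Let $\Sigma$ be admissible.
\begin{enumerate}
\item[(i)] For any admissible $\Sigma'\subset\Sigma$, the natural map
$G_{\Sigma'}\otimes_{A_{\Sigma'}}A_\Sigma\to G_\Sigma$ is injective.
\item[(ii)] If $|\Sigma\cap H|\le2r+1$, then $\rk G_\Sigma\le r-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We may assume $\Sigma'=\Sigma\setminus\{\alpha\}$. The source is
$G_{\Sigma'}\otimes_{K_{\Sigma'}}K_\Sigma$ if $\alpha\in H$ and
$G_{\Sigma'}\otimes_KC_\alpha$ if $\alpha\in Q$, and $\partial_\alpha^v$
acts on it through the second factor. Let
$\theta=\sum\theta_i\otimes\lambda_i$ be in the kernel, and lift each
$\theta_i$ to a linear map $\tilde\theta_i:V\to V\otimes A_{\Sigma'}$. Then
$u_w=\sum\tilde\theta_i(w)\lambda_i$ is in $N_\Sigma$ for all $w\in V$.

Let $B(v,w)\in V_\Sigma$ be the class of $\partial_\alpha^vu_w$. As a
function of $v$, it is a multiplier by Lemma \ref{basic}(i). As a function
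of $w$, it is the image of $\partial_\alpha^v\theta$ in $G_\Sigma$. So
$B=0$ by Lemma \ref{bilinear}, which means that the kernel is stable under
the $\partial_\alpha^v$. It is also a right submodule, and it is stable
under $\sigma_\alpha$ if $\alpha\in Q$. By Lemma \ref{descent} it is
generated by elements of $G_{\Sigma'}$. Since
$G_{\Sigma'}\subset G_\Sigma$, it is zero.

(ii) Choose a set $H'$ of $r$ indices in $H\setminus\Sigma$, so that
$\Sigma''=\Sigma\cup H'$ is admissible. The map
$$\bigoplus_{\alpha\in H'}G_\Sigma\otimes_{K_\Sigma}K_{\Sigma''}
\to V_\Sigma\otimes_{K_\Sigma}K_{\Sigma''},\qquad
(\theta_\alpha)\mapsto\sum\theta_\alpha(\ell_\alpha),$$
is injective. Indeed, if the sum is zero, apply $\partial_\alpha^v$ and map
to $V_\Omega$. By Lemma \ref{basic}(iii), $\theta_\alpha$ has zero image in
$G_{\Sigma''}$, and so $\theta_\alpha=0$ by (i). Hence
$r\cdot\rk G_\Sigma\le b-2<r^2$.
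\end{proof}

We can now remove the Clifford coefficients. If $E$ is a vector space over
a field $K'\supset k$, a $K'$-subspace $P\subset E\otimes V$ can be viewed
as a matrix of linear forms with $\dim E$ rows. For a nonzero linear map
$\chi$ from $E$ to the algebraic closure $\overline{K'}$, we write
$P_\chi\subset V\otimes\overline{K'}$ for the span of
$(\chi\otimes1)(P)$. This is the span of the entries of the combination of
rows given by $\chi$.

\begin{proposition}\label{matrix}
There are a field $K'\supset K$, a $K'$-vector space $E$ of dimension
$\varphi\le r-1$, a nonzero vector $\iota\in E$, a subspace
$P\subset E\otimes V$ and an integer $c$ with $2\le c\le b-1$, such that:
\begin{enumerate}
\item[(i)] $P_\chi\ne0$ for every $\chi\ne0$, and $\dim P_\chi\ge c$ if
moreover $\chi(\iota)=0$.
\item[(ii)] The space spanned by the $\varphi\times\varphi$ minors of $P$
has a basis with coefficients in $K$.
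\item[(iii)] Every form $\Delta$ in this space satisfies
$\Delta R_2\subset\fa$.
\end{enumerate}
\end{proposition}

\begin{proof}
{\it Step 1: a stationary set.} Consider the types $(1+2s,j+2s)$ for
$s=0,\dots,r$. By Lemma \ref{monotone}, the corresponding ranks of $G$ form
a nondecreasing sequence of $r+1$ positive integers smaller than $r$. Two
consecutive ones are therefore equal. Let $\Sigma$ be a set of the larger
of these two types, and put $G=G_\Sigma$, $\varphi=\rk G$ and
$K'=K_\Sigma$. By Lemma \ref{monotone}(i) and Remark \ref{ranks},
\begin{equation}\label{stationary}
G=G_{\Sigma'}\otimes_{A_{\Sigma'}}A_\Sigma\quad
\text{whenever }\Sigma'\subset\Sigma\text{ and }|\Sigma\setminus\Sigma'|\le2 .
\end{equation}

Taking $\Sigma'=\Sigma\setminus\{\alpha\}$, we get an action of
$\partial_\alpha^v$ on $G$ for every $\alpha\in\Sigma$. If $\alpha\in Q$, we
get an action of the whole algebra $\End_K(C_\alpha)$. Taking
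$\Sigma'=\Sigma\setminus\{\alpha,\beta\}$, we see that the operators
attached to different indices commute. Let $C=A_{\Sigma\cap Q}$. Then $G$
is a module over $\End_K(C)$, and so
$$G=E\otimes_KC,\qquad\text{where }
E=\bigcap_{\alpha\in\Sigma\cap Q}G_{\Sigma\setminus\{\alpha\}} .$$
The $K'$-space $E$ has dimension $\varphi$, contains $\iota$, and is stable
under the $\partial_\alpha^v$ with $\alpha\in\Sigma\cap H$.

\smallskip
{\it Step 2: the matrix.} All these operators act on $G\otimes V$ through
$G$. For $\theta\in G$ and $\alpha\in\Sigma$, put
$\ell_\alpha\theta=\sum_ic_{\alpha i}\theta\otimes x_i\in G\otimes V$. Here
$c_{\alpha i}$ acts as a scalar if $\alpha\in H$, and by left
multiplication on the factor $C_\alpha$ if $\alpha\in Q$. The rules
\eqref{rules} remain valid, with $v$ standing for
$\theta\mapsto\theta\otimes v$.

Let $\K$ be the kernel of the evaluation map
$\ev:G\otimes V\to V_\Sigma$. For $\kappa\in\K$ and $\alpha\in\Sigma$,
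define
$$\tau_\alpha(\kappa):V\to V_\Sigma,\qquad
v\mapsto\ev(\partial_\alpha^v\kappa).$$
This is a multiplier. To see it, write
$\kappa=\sum\theta_i\lambda_i\otimes w_i$ with
$\theta_i\in G_{\Sigma\setminus\{\alpha\}}$ and $\lambda_i$ in $K_\Sigma$ or
$C_\alpha$, choose lifts $\tilde\theta_i$ as in Lemma \ref{monotone}, and
apply Lemma \ref{basic}(i) to
$\sum\tilde\theta_i(w_i)\lambda_i\in N_\Sigma$. The map
$\tau_\alpha:\K\to G$ is right $A_\Sigma$-linear, because the additional
term in the Leibniz rule is killed by $\ev$. Put
$$\kappa^\flat=\kappa-\sum_{\alpha\in\Sigma}\ell_\alpha\tau_\alpha(\kappa),
\qquad\K^\flat=\{\kappa^\flat\ |\ \kappa\in\K\}.$$
Thus $\K^\flat$ is a right submodule of $G\otimes V$, and
\begin{equation}\label{same}
\K+\sum_{\alpha\in\Sigma}\ell_\alpha G=\K^\flat+\sum_{\alpha\in\Sigma}\ell_\alpha G .
\end{equation}

We claim that $\K^\flat$ is stable under $\partial_\beta^w$ for all
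$\beta\in\Sigma$ and $w\in V$. Given $\kappa\in\K$, the element
$\kappa'=\partial_\beta^w\kappa-\tau_\beta(\kappa)\otimes w$ is in $\K$, and
\eqref{rules} gives
$$\partial_\beta^w\kappa^\flat=\kappa'-\sum_\alpha\eps_{\alpha\beta}\,
\ell_\alpha\partial_\beta^w\tau_\alpha(\kappa).$$
So $\partial_\beta^w\kappa^\flat=(\kappa')^\flat$, provided that the
multiplier
$\tau_\alpha(\kappa')-\eps_{\alpha\beta}\partial_\beta^w\tau_\alpha(\kappa)$
is zero for each $\alpha$. Its value at $v$ is
$$B_{\alpha\beta}(v,w)=\ev(\partial_\alpha^v\partial_\beta^w\kappa)
-\big(\partial_\alpha^v\tau_\beta(\kappa)\big)(w)
-\eps_{\alpha\beta}\big(\partial_\beta^w\tau_\alpha(\kappa)\big)(v).$$
Since $\ev(\kappa)=0$, the second rule in \eqref{rules} shows that
$B_{\alpha\beta}(v,w)=\eps_{\alpha\beta}B_{\beta\alpha}(w,v)$. Hence
$B_{\alpha\beta}$ is a multiplier in each variable. It vanishes by Lemma
\ref{bilinear}, and the claim is proved.

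For $\beta\in\Sigma\cap Q$ we have
$\tau_\alpha\sigma_\beta=\eps_{\alpha\beta}\sigma_\beta\tau_\alpha$ and
$\ell_\alpha\sigma_\beta=\eps_{\alpha\beta}\sigma_\beta\ell_\alpha$, so
$\K^\flat$ is stable under $\sigma_\beta$ too. By Lemma \ref{descent}(i),
$$\K^\flat=P\otimes_KC$$
for a $K'$-subspace $P\subset E\otimes V$. This subspace is stable under
the $\partial_\beta^w$ with $\beta\in\Sigma\cap H$. We set
$c=n+1-|\Sigma|$, which lies between $2$ and $b-1$ by Lemma \ref{defect}.

\smallskip
{\it Step 3: the three properties.} Extend scalars to $\overline{K'}$. A
nonzero $\chi$ induces a surjection of $G\otimes V$ onto
$$W_\chi=\Big(\big((V\otimes\overline{K'})/P_\chi\big)\otimes_KC\Big)
\Big/\sum_{\alpha\in\Sigma}\ell_\alpha(\overline{K'}\otimes_KC),$$
a module of rank at least $c-\dim P_\chi$. By \eqref{same}, this surjection
kills $\K$. It therefore factors through $(G\otimes V)/\K=V_\Sigma$, whose
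rank is at most $c-1$ by Lemma \ref{defect}. Hence $P_\chi\ne0$. The module
$V_\Sigma$ is generated by the image of $\iota\otimes V$, so $W_\chi=0$ when
$\chi(\iota)=0$. This proves (i).

Choose a basis $\theta_1=\iota,\theta_2,\dots,\theta_\varphi$ of $E$. The
minor $\Delta$ of $\kappa_1,\dots,\kappa_\varphi\in P$ is given by
$\kappa_1\wedge\dots\wedge\kappa_\varphi=
(\theta_1\wedge\dots\wedge\theta_\varphi)\otimes\Delta$. Differentiating
this equality, we see that the span of the minors is stable under the
$\partial_\beta^w$ with $\beta\in\Sigma\cap H$. So (ii) follows from Lemma
\ref{descent}(ii).

Finally, fix $g,w\in V$ and consider the map
$$\Psi:G\otimes V\to(R\otimes A_\Omega)/\fa,\qquad
\theta\otimes f\mapsto fg\,\theta(w).$$
By Lemma \ref{basic}(ii) it equals $wg\cdot\ev$, so it kills $\K$. It also
kills $\ell_\alpha G$. Indeed, by \eqref{stationary} it is enough to
consider $\theta=\theta'\lambda$ with
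$\theta'\in G_{\Sigma\setminus\{\alpha\}}$ and $\lambda$ in $K_\Sigma$ or
$C_\alpha$. A lift $\tilde\theta'(w)\in V\otimes A_{\Sigma\setminus\{\alpha\}}$
commutes with the $c_{\alpha i}$, and so
$\Psi(\ell_\alpha\theta)=\ell_\alpha g\,\tilde\theta'(w)\lambda\equiv0$. By
\eqref{same}, $\Psi$ kills $P$. In other words,
$\sum_if_i\cdot g\theta_i(w)\equiv0$ whenever
$\sum_i\theta_i\otimes f_i\in P$. The forms $f_i\in V\otimes K'$ are central,
so Cramer's rule gives $\Delta\cdot g\theta_1(w)=\Delta gw\equiv0$ for every
minor $\Delta$. This is (iii).
\end{proof}

\section{Finite intersections of many quadrics}

The minors of the matrix $P$ divide $Z$ into two parts, which we count by
different methods. The first lemma deals with the points where some minor
does not vanish. It does not assume that $R_2\not\subset\fa$.

\begin{lemma}\label{off}
Let $f\in R_l\otimes K$ be a form of degree $l$, with $1\le l\le r+1$, that
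belongs to $\fa$. Then $f$ is nonzero at no more than
$2^{j+2r}(b+1)^{6r}$ points of $Z$.
\end{lemma}

\begin{proof}
We first show, by induction on $m$, that every $z\in fM_m$ can be written
in $M\otimes_KK_\Omega$ as
$$z=\sum_\mu\mu\,h_\mu,\qquad h_\mu\in M_{l-1}\otimes_KK_\Omega,$$
where $\mu$ runs over the monomials of degree $m+1$ in the $\ell_\alpha$
with $\alpha\in H$. For $m=0$ this is the hypothesis. Given such an
expression and $v\in V$, apply the operator
$\sum_{\alpha\in H}\ell_\alpha\partial_\alpha^v$. It kills $z$, which is
defined over $K$, and it sends $\mu$ to $(m+1)v\mu$. Hence
$$(m+1)\,vz=-\sum_{\alpha\in H}\sum_\mu\ell_\alpha\mu\,\partial_\alpha^vh_\mu,$$
and this completes the induction, because $M_{m+1}=VM_m$. Taking $m=b-1$
and using Lemma \ref{size}, we obtain
\begin{equation}\label{upper}
\dim_KfM_{b-1}\le\binom{b+5r}{5r}\dim_KM_{l-1}\le(b+1)^{6r}\dim_KA_Q .
\end{equation}

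Now choose coordinates for each $p\in Z$ and put
$$E_p=A_Q\Big/\sum_{\alpha\in Q}\ell_\alpha(p)A_Q
=\bigotimes_{\alpha\in Q}C_\alpha/\ell_\alpha(p)C_\alpha .$$
Since $\ell_\alpha(p)^2=q_\alpha(p)=0$, we have
$\dim_KE_p\ge2^{-|Q|}\dim_KA_Q$. The evaluation map
$M_m\to\bigoplus_{p\in Z}E_p$ is surjective for large $m$. As
$\ell_o(p)\ne0$ for all $p$, the second part of Lemma \ref{size} shows that
it is already surjective for $m=b-1$. Therefore $fM_{b-1}$ maps onto the
sum of the $E_p$ with $f(p)\ne0$. Comparing with \eqref{upper} gives the
result.
\end{proof}

For the remaining points we only need B\'ezout's theorem.

\begin{lemma}\label{on}
Let $P$ be as in Proposition \ref{matrix}, and let $Z_1\subset Z$ be the set
of points where all its $\varphi\times\varphi$ minors vanish. Then all but
at most $2^{j+5r}b^r$ points of $Z_1$ lie on a union of at most $b^r$
hyperplanes.
\end{lemma}

\begin{proof}
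We work over $\overline{K'}$ and regard $\chi$ as a point of
$\P^{\varphi-1}$. For each $p\in Z_1$ there is a point $\chi_p$ such that all
the forms in $P_{\chi_p}$ vanish at $p$.

The set of those $\chi$ with $\dim P_\chi<c$ is defined by forms of degree
$c$. By Proposition \ref{matrix}(i) it misses the hyperplane
$\chi(\iota)=0$. It is therefore finite, with at most
$c^{\varphi-1}\le b^r$ elements. For each of them $P_\chi\ne0$, so the points
of $Z$ where $P_\chi$ vanishes lie on a hyperplane. This hyperplane can be
chosen over $k$, because the points are defined over $k$.

It remains to count the points $p$ with $\dim P_{\chi_p}\ge c$. Choose $c$
general elements of $P$. They define $c$ equations of bidegree $(1,1)$ on
$\P^{\varphi-1}\times\P^n$. Let $U\subset\P^{\varphi-1}$ be the open set over
which they give independent linear forms. It contains all the points
$\chi_p$ under consideration. Over $U$ the solutions form a
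$\P^{n-c}$-bundle. Let $Y$ be its closure and $W$ the image of $Y$ in
$\P^n$. Then $W$ is an irreducible variety containing our points. The set
$\Sigma$ in the proof of Proposition \ref{matrix} has at most $j+4r+1$
elements, so
$$\dim W\le\dim Y=\varphi-1+n-c=\varphi+|\Sigma|-2\le j+5r .$$

Let $i=\dim Y-\dim W$. Cut $Y$ with $\dim W$ general hyperplanes of $\P^n$
and $i$ general hyperplanes of $\P^{\varphi-1}$. We get a finite set of at
least $\deg W$ points. They lie over $U$, so they are isolated solutions of
the system formed by these hyperplanes and the $c$ bilinear equations. The
bihomogeneous B\'ezout theorem gives
$\deg W\le\binom c{\varphi-1-i}\le b^r$. Finally, since $Z$ is finite,
$\dim W$ general quadrics of $I$ meet $W$ in a finite set. Hence
$|W\cap Z|\le2^{\dim W}\deg W\le2^{j+5r}b^r$.
\end{proof}

\begin{theorem}\label{main}
Let $Z\subset\P^n$ be a finite set which is the intersection of $n+e$
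linearly independent quadrics, with $e\ge1$. Let
$\binom{b-1}2<e\le\binom b2$ and $r=\lceil\sqrt b\,\rceil$. Then there is a
union of at most $b^r$ hyperplanes that contains all but at most
$$(b+1)^{8r}\,2^{\,n-b}$$
points of $Z$.
\end{theorem}

\begin{proof}
We may assume that $Z$ spans $\P^n$, so that the previous constructions
apply. Let $x\in V$ be a form that vanishes nowhere on $Z$. If
$R_2\subset\fa$, Lemma \ref{off} applied to $f=x^2$ gives
$|Z|\le2^{j+2r}(b+1)^{6r}$.

Otherwise, take $P$ as in Proposition \ref{matrix} and $Z_1$ as in Lemma
\ref{on}. By Proposition \ref{matrix}(ii), there is a linear combination
$\Delta$ of the minors, with coefficients in $K$, that vanishes nowhere on
$Z\setminus Z_1$. By Proposition \ref{matrix}(iii), the form
$f=\Delta x^2$ is in $\fa$. Its degree is $\varphi+2\le r+1$, so Lemma
\ref{off} bounds $|Z\setminus Z_1|$.

In both cases, the number of points outside a union of at most $b^r$
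hyperplanes does not exceed
$$2^{j+2r}(b+1)^{6r}+2^{j+5r}b^r\ \le\ 2^{j+2r+1}(b+1)^{6r}
\ =\ 4^{r+1}(b+1)^{6r}\,2^{n-b}.$$
Since $r\ge2$ and $b\ge2$, we have $4^{r+1}\le8^r\le(b+1)^{2r}$.
\end{proof}

\begin{corollary}\label{lgp}
For all $n$ and all $e$ with $1\le e\le\binom n2$,
$$(b+1)\,2^{n-b}\ \le\ \delta(n,e)\ \le\ (b+1)^{9r}\,2^{n-b}.$$
In particular
$\log_2\delta(n,e)=n-\sqrt{2e}+O(e^{1/4}\log(e+1))$, with an absolute
implied constant.
\end{corollary}

\begin{proof}
The lower bound is Example \ref{sharp}. A hyperplane contains at most
$n\le b\,2^{n-b}$ points of a set in linearly general position. So Theorem
\ref{main} gives $\delta(n,e)\le\big((b+1)^{8r}+b^{r+1}\big)2^{n-b}$. The last
assertion follows from $b=\sqrt{2e}+O(1)$.
\end{proof}

Points in uniform position are in linearly general position, and the points
of Example \ref{sharp} are in uniform position (see \cite{EH}). So the same
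estimate holds for the maximum considered in \cite{EGH}. We turn to
varieties of positive dimension.

\begin{corollary}\label{varieties}
Let $X\subset\P^N$ be an irreducible nondegenerate variety of codimension
$n$. Suppose that $X$ lies on $n+e$ independent quadrics, with $e\ge1$,
whose intersection has the same dimension as $X$. Then
$$\deg X\le(b+1)^{9r}\,2^{n-b}.$$
Consequently, if $\deg X\ge2^{n-s}$ with $s\ge2$, then
$e\le\frac12s^2+O(s^{3/2}\log s)$. The implied constant is absolute, and the
coefficient $\frac12$ cannot be lowered.
\end{corollary}

\begin{proof}
We cut with general hyperplanes, one at a time. At each step the variety
being cut is irreducible and nondegenerate, so no quadric containing it
contains a hyperplane, and the quadrics stay independent. We end with
$\deg X$ points in linearly general position in $\P^n$, lying on $n+e$
independent quadrics with finite intersection. So Corollary \ref{lgp}
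applies.

If $\deg X\ge2^{n-s}$, we get $b\le s+9r\log_2(b+1)$. Hence
$b\le s+O(\sqrt s\log s)$, and $e\le\binom b2$ gives the second bound. The
curves of Example \ref{sharp} have $e=\binom b2$ and
$\deg X\ge2^{n-b}$, which shows that $\frac12$ is optimal.
\end{proof}

Let $L$ be a very ample line bundle on an irreducible variety $X$ of
dimension $m$, with $h^0(L)=N+1$. Arrondo's bound (\cite{Ar}, Corollary 3.9)
gives $h^0(L^2)\ge2N+m$, and Castelnuovo's bound on the number of quadrics
gives $h^0(L^2)\ge(m+1)(N+1)-\binom{m+1}2$. When Arrondo's question has a
positive answer for $(X,L,L)$, the logarithm of the degree can be added to
the dimension:

\begin{corollary}\label{torelli}
Let $L$ be a very ample line bundle on an irreducible variety $X$, with
$h^0(L)=N+1\ge3$, and put $\mu=\dim X+\log_2\deg_LX$. Suppose that the set of
jumping hyperplanes of the Schwarzenberger bundle of $(X,L,L)$ has the same
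dimension as $X$; this holds, in particular, if all of them come from points
of $X$. Then
$$h^0(L^2)\ \ge\ (\mu+1)(N+1)-\frac{\mu(\mu+1)}2-O(N^{3/2}\log N),$$
with an absolute implied constant.
\end{corollary}

\begin{proof}
Let $n=N-\dim X$, and let $n+e$ be the number of independent quadrics
containing $X$. By Lemma \ref{jumping}, their intersection has the dimension
of $X$. Hence $e\ge0$, and $\deg X=2^{n-s}$ with $s=N-\mu$ and
$0\le s\le N$. By Corollary \ref{varieties},
$e\le\frac12s(s+1)+O(N^{3/2}\log N)$. Therefore
$$h^0(L^2)\ge\binom{N+2}2-n-e\ge\binom{N+2}2-\frac{s(s+1)}2-O(N^{3/2}\log N),$$
and this is the stated inequality.
\end{proof}

\begin{remark}
Theorem \ref{main} asks nothing about the position of the points, so it also
applies to subsets of the cube $\{0,1\}^n$, which is a complete intersection
of quadrics. If $e$ independent multilinear polynomials of degree at most two
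vanish on such a subset, then all of it, except for a fraction
$2^{-(1-o(1))\sqrt{2e}}$ of the cube, lies on $2^{o(\sqrt e)}$ affine
hyperplanes.
\end{remark}

\begin{remark}
Our upper bound exceeds the conjectured value \eqref{conj} by a factor
$2^{O(\sqrt b\log b)}$, and we have made no effort to reduce the constants.
It improves on B\'ezout's theorem only for large $e$. It always determines
$\log(2^n/\delta(n,e))$ asymptotically as $e\to\infty$. It determines
$\log\delta(n,e)$ itself only when $n-b$ is large compared with
$\sqrt n\log n$, so it does not contain Castelnuovo's lemma or the results of
\cite{EH} and \cite{Pe}. The square root comes from Lemmas \ref{bilinear} and
\ref{monotone}, which need about $\sqrt b$ spare generic forms. The exact
conjecture would require control of the last few sections, where none is
left.
\end{remark}

\begin{remark}
It is natural to ask whether Corollary \ref{varieties} remains true when $X$
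is only an irreducible component of the intersection of the quadrics, and the
other components have larger dimension. The obstacle is Lemma \ref{division}:
without a regular sequence in $I$ the Clifford algebras can have zero
divisors, and the ranks of Section 2 need not be integers. The same obstacle
appears for Steiner bundles that are not symmetric, because bilinear
equations, regarded as quadrics, vanish on two large linear spaces.
\end{remark}

\end{document}
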